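\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\dspover}{\overline{\dim}_{\mathsf{sp}}}
\newcommand{\dspunder}{\underline{\dim}_{\mathsf{sp}}}
\newcommand{\dcg}{\overline{\dim}_{\mathsf{cg}}}

\title{Subdiffusivity above dimension two, and the\\ spectral dimension of graphs with small separators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on a planar graph of uniform polynomial growth of degree $d>2$, the random walk is subdiffusive by a power, from every starting vertex. This is the subdiffusivity conjecture of Benjamini and Papasoglu (2011), previously known for unimodular random graphs with $d>3$. The proof applies to all graphs that exclude a fixed minor, even coarsely. For unimodular random graphs with fluctuating volumes, we find the sharp tail condition on the volume of a ball that forces subdiffusivity, and we settle the borderline case $d=3$.

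We also determine what separators alone imply about the spectral dimension. A bounded-degree distributional limit of graphs with separators of size $n^{1-1/k}$ has spectral dimension at most $k+1$, and this is optimal for every $k>1$. In particular, separators of size $n^{\e}$ do not imply recurrence.
\end{abstract}

\section{Introduction}

Planarity constrains the random walk in two well-known ways. Benjamini and Schramm \cite{BS01} proved that bounded-degree distributional limits of finite planar graphs are recurrent. And when balls grow faster than quadratically, as in the models of two-dimensional quantum gravity, the walk is expected to be slow. Benjamini and Papasoglu \cite{BP11} conjectured that it is subdiffusive on every planar graph satisfying
\begin{equation}\label{eq:uniform}
C^{-1}r^d\le |B(x,r)|\le Cr^d\qquad\forall x\in V(G),\ r\ge1,
\end{equation}
for some $d>2$, and they proposed the speed exponent $1/d$.

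Lee \cite{Lee21} approached both phenomena by reweighting the graph metric. He extended the recurrence theorem to graphs with an excluded minor, and he bounded the speed exponent of a unimodular planar graph satisfying \eqref{eq:uniform} by $1/(d-1)$. This gives subdiffusivity for $d>3$. There were reasons to doubt the conjecture in the remaining range. Ebrahimnejad and Lee \cite{EL21} disproved the exponent $1/d$ and showed that $1/(d-1)$ is optimal for $d>3$. Angel and Nachmias (see \cite[\S1.4]{Lee21}) found diffusive unimodular planar graphs of non-uniform growth $r^{3-\e}$.

We show that the conjecture holds for all $d>2$, with no stationarity assumption. The gap between $2$ and $3$ is due to \emph{funnels}: using binary trees, one can squeeze $r^{d-1}$ parallel paths of length $r$ through $r^{d-2}$ vertices while changing their resistance by a bounded factor. So a separator may be a full power of $r$ smaller than the volume suggests without slowing the walk. We prove that funnels must leave a trace in the volumes of balls, and that for the spectral dimension they account for exactly one extra dimension.

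\subsection{Uniform volume growth and subdiffusivity}

An \emph{$s$-fat $K_h$ minor} in $G$ consists of connected sets $B_1,\dots,B_h$ and, for each $i<j$, a path $P_{ij}$ from $B_i$ to $B_j$. Any two of these objects must be at distance greater than $s$, except for the pairs $(P_{ij},B_i)$ and $(P_{ij},B_j)$. Say that $G$ \emph{coarsely excludes $K_h$} if it has no $s$-fat $K_h$ minor for some $s\ge0$. This holds with $s=0$ if $G$ has no $K_h$ minor, and the property is invariant under quasi-isometries \cite{GP25}.

In place of \eqref{eq:uniform} we use the weaker assumption that, for some $2<d\le D$,
\begin{equation}\label{eq:growth}
C^{-1}\Big(\frac Rr\Big)^d\le\frac{|B(x,R)|}{|B(x,r)|}\le C\Big(\frac Rr\Big)^D\qquad\forall x\in V(G),\ \tfrac12\le r\le R.
\end{equation}
Let $\{X_t\}$ denote the simple random walk.

\begin{theorem}\label{thm:main}
Suppose that $G$ coarsely excludes $K_h$ for some $h$ and satisfies \eqref{eq:growth} with $d>2$. Then there are $\beta>2$ and $c>0$ such that for every $x\in V(G)$ and all integers $r,T\ge1$,
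\[
\Pr_x\Big[\max_{t\le T}\dist(x,X_t)\ge r\Big]\le2\exp\Big(-c\big(r^\beta/T\big)^{1/(\beta-1)}\Big).
\]
In particular, $\sup_x\E_x\big[\max_{t\le T}\dist(x,X_t)\big]\le O(T^{1/\beta})$.
\end{theorem}

The lattices $\Z^2$ and $\Z^3$ show that neither $d>2$ nor the excluded minor can be dropped.

\subsection{Fluctuating volumes}

Random planar maps do not satisfy \eqref{eq:uniform}. For a unimodular random graph $(G,\rho)$, the natural substitute is tightness:
\begin{equation}\label{eq:tight}
\lim_{\kappa\to0}\ \inf_{r\ge1}\ \Pr\big[\kappa r^d\le|B(\rho,r)|\le r^d/\kappa\big]=1.
\end{equation}
What matters then is the upper tail $\tau(x):=\sup_{r\ge1}\Pr[|B(\rho,r)|\ge xr^d]$.

\begin{theorem}\label{thm:random}
Let $(G,\rho)$ be an ergodic unimodular random graph with $\E[\deg(\rho)]<\infty$ and no $K_h$ minor, satisfying \eqref{eq:tight} for some $d>2$. Assume that one of the following holds:
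\begin{enumerate}
\item[(A)] $\tau(x)=o(x^{-1/(d-2)})$ as $x\to\infty$;
\item[(B)] $d\ge3$ and the degrees are uniformly bounded.
\end{enumerate}
Then $\dist(X_0,X_T)/\sqrt T\to0$ in probability, where $X_0=\rho$.
\end{theorem}

Thus if $|B(\rho,r)|/r^d$ has bounded $q$th moments, then $d>2+1/q$ suffices. Condition (A) is sharp.

\begin{theorem}\label{thm:example}
For every $d\in(2,3)$ there is an ergodic unimodular planar graph with degrees at most $6$ that satisfies \eqref{eq:tight} and $\tau(x)\le O(x^{-1/(d-2)})$, and for which $\liminf_T\Pr[\dist(X_0,X_T)\ge\sqrt T]>0$.
\end{theorem}

\subsection{Separators and the spectral dimension}

For real $k>1$, say that a family of finite graphs has \emph{$k$-dimensional separators} if there is a constant $C$ such that every $n$-vertex subgraph of a member can be broken into components of size at most $2n/3$ by deleting at most $Cn^{1-1/k}$ vertices. Planar graphs have $k=2$, and tangency graphs of sphere packings in $\R^k$ have $k$-dimensional separators \cite{MTTV97}. In both cases, bounded-degree limits have spectral dimension at most $k$ \cite{Lee21,Lee18}. One may ask whether the separators are the reason.

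Write $\dspover(G)$ and $\dspunder(G)$ for the limit superior and limit inferior of $-2\log p_{2T}(\rho,\rho)/\log T$. The upper conformal growth exponent of \cite{Lee21} is
\[
\dcg(G,\rho):=\inf_\omega\limsup_{R\to\infty}\frac{\log\|\#B_\omega(\rho,R)\|_{L^\infty}}{\log R},
\]
where $\omega$ ranges over unimodular vertex weights with $\E[\omega(\rho)^2]=1$, and $B_\omega$ is the ball in the weighted path metric. By \cite[Thm.~1.2]{Lee21}, if $\Pr[\deg(\rho)>n]$ decays faster than every power of $n$, then almost surely $\dspover(G)\le\dcg(G,\rho)$.

\begin{theorem}\label{thm:sep}
If $(G,\rho)$ is a distributional limit of finite graphs with $k$-dimensional separators, then $\dcg(G,\rho)\le k+1$. Hence, if the degree tails decay faster than every power, then $\dspover(G)\le k+1$ almost surely.
\end{theorem}

\begin{theorem}\label{thm:transient}
For all $k>1$ and $\e>0$, there is a distributional limit $(G,\rho)$ of bounded-degree finite graphs with $k$-dimensional separators such that $\dspunder(G)\ge k+1-\e$ almost surely. If $\e<k-1$, then $G$ is almost surely transient.
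\end{theorem}

So the recurrence theorem of \cite{BS01} is not a consequence of the planar separator theorem, or of any separator theorem with a positive exponent.

\subsection{Discussion and related work}

For particular models much more is known. Subdiffusivity of the UIPQ was proved in \cite{BC13}, the exponents of the UIPT and related maps were found in \cite{GM21,GH20}, and an invariance principle for tree-weighted maps appears in \cite{Hol26}. These works use exact descriptions of the models. Our results use only volume growth or separators, and they are correspondingly less precise: $\beta$ depends on the constants in \eqref{eq:growth} and on $h$, and Theorem~\ref{thm:random} gives no rate.

\medskip\noindent{\bf Sources of the methods.}
Bounding the speed through a weight of small area is Lee's method \cite{Lee21}; see also \cite{GL22}. Lemma~\ref{lem:barrier} is a coarse, fractional version of the annulus separators of \cite{BP11}. Its proof samples paths from a flow to build a minor, as in \cite{BLR10,KLPT11}. Gaining a small factor at each scale is in the spirit of Keith and Laakso's work on conformal dimension \cite{KL04}. The passage to pointwise estimates uses the method of Davies \cite{Dav87} and the chaining argument of Barlow and Bass \cite{BB89}. Sampling from a flow to contradict small separators also appears in \cite{GM09}. The graphs in Theorem~\ref{thm:transient} are Laakso-type graphs \cite{Laa00,Bar04} with funnels added.

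\medskip\noindent{\bf The examples of Angel and Nachmias.}
Diffusive examples with $d$ close to $3$ are due to Angel and Nachmias. We know their construction only from its description in \cite[\S1.4]{Lee21}, and ours may be similar. That description allows moment bounds of every order $q$ for $|B(\rho,r)|/r^d$. By Theorem~\ref{thm:random}, an ergodic diffusive example can satisfy these only for $q\le1/(d-2)$.

\subsection{Preliminaries}

Graphs are locally finite and, unless they arise as subgraphs, connected. Paths are finite and simple. Balls are closed, and $A^r$ is the set of vertices within distance $r$ of $A$. We assume $h\ge3$ and write $m:=\binom h2$.

A \emph{weight} is a function $\omega:V(G)\to\R_+$. It gives the edge $\{x,y\}$ length $\frac12(\omega(x)+\omega(y))$, which defines $\len_\omega$, $\dist_\omega$ and $B_\omega$. Call $\omega$ \emph{$s$-admissible} if $\dist_\omega\ge\dist-s$. Since $\len_\omega$ is linear in $\omega$, this is a convex condition.

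For an integer $R\ge1$, an \emph{$R$-crossing} is a path that ends on first reaching distance $R$ from its starting point. Every path from $x$ to $y$ can be cut into consecutive $R$-crossings and a remainder, and there are at least $\dist(x,y)/R-1$ crossings. Therefore
\begin{equation}\label{eq:cross}
\len_\omega(\gamma)\ge R\text{ for every $R$-crossing }\gamma\quad\Longrightarrow\quad\omega\text{ is $R$-admissible.}
\end{equation}

We refer to \cite{AL07} for unimodular random graphs, distributional limits and the Mass-Transport Principle. If $(G,\rho)$ is unimodular, possibly with marks, and $\E[\deg(\rho)]<\infty$, let $\tilde\Pr$ be its law biased by $\deg(\rho)$. Under $\tilde\Pr$, the process $(G,X_t)$ is a stationary reversible Markov chain. If $(G,\rho)$ is ergodic, the only functions fixed by its Markov operator are the constants \cite[\S4]{AL07}.

\section{Barriers from excluded minors}

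This is the only section that uses the excluded minor. Roughly, we show that at resolution $u$, the short crossings of a region of diameter $R$ can be blocked by $O(R/u)$ balls.

\begin{lemma}\label{lem:barrier}
Let $u\ge0$, $\ell\ge\max(u,1)$ and $n\ge(2\ell+1)/(u+1)$ be integers, and put $R:=6m\ell$. Suppose that $G$ has no $u$-fat $K_h$ minor, and that $Y\subseteq V(G)$ has at most $\Lambda$ points in each ball of radius $4R$. Then for each $y\in Y$ there is a measure $\mu_y$ on $B(y,3R)$ of mass at most $h^3\Lambda^mn$ such that $\mu:=\sum_y\mu_y$ satisfies
\[
\mu(\gamma^{2u})\ge1
\]
for every $R$-crossing $\gamma\subseteq Y^\ell$ that can be covered by $n$ balls of radius $u$. The measures can be chosen as equivariant functions of $(G,Y)$.
\end{lemma}

\begin{proof}
Consider an $m$-tuple $(y_{ij})_{i<j}$ of points of $Y$ with pairwise distances in $(3\ell,3R]$. Let $\Gamma$ be the finite set of $R$-crossings that meet every ball $B(y_{ij},\ell)$ and can be covered by $n$ balls of radius $u$. We claim that some measure $\nu$ of mass at most $h^3n$ satisfies $\nu(\gamma^{2u})\ge1$ for all $\gamma\in\Gamma$.

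If not, linear programming duality gives a random $\gamma\in\Gamma$ with $\Pr[z\in\gamma^{2u}]<1/(h^3n)$ for every vertex $z$. Hence, for every set $S$ covered by $n$ balls of radius $u$,
\begin{equation}\label{eq:avoid}
\Pr[\dist(S,\gamma)\le u]<h^{-3}.
\end{equation}
Take independent copies $\gamma_1,\dots,\gamma_h$. Let $P_{ij}$ be a path from $\gamma_i$ to $\gamma_j$ inside $B(y_{ij},\ell)$ with at most $2\ell$ edges, chosen as a function of $(\gamma_i,\gamma_j)$. It is covered by $n$ balls of radius $u$. Distinct paths $P_{ij}$ are at distance greater than $\ell\ge u$.

Apply \eqref{eq:avoid} to the pairs $(\gamma_i,\gamma_j)$, and to the pairs $(P_{ij},\gamma_l)$ with $l\notin\{i,j\}$. There are fewer than $h^3$ such pairs, so with positive probability each is at distance greater than $u$. This is a $u$-fat $K_h$ minor, and the claim follows.

Choose the measure $\nu$ of least Euclidean norm. It is supported on $\bigcup_{\gamma\in\Gamma}\gamma^{2u}\subseteq B(y_{12},3R)$. Let $\mu_y$ be the sum of these measures over the at most $\Lambda^m$ tuples with $y_{12}=y$.

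Finally, an $R$-crossing $\gamma\subseteq Y^\ell$ has vertices at distances $6\ell,12\ell,\dots,6m\ell$ from its start. Choose a point of $Y$ within distance $\ell$ of each. These points have pairwise distances in $[4\ell,3R]$, so they form one of our tuples.
\end{proof}

\section{Subdiffusivity under uniform growth}

In this section $G$ is as in Theorem~\ref{thm:main}. Taking $r=1/2$ in \eqref{eq:growth} gives $|B(x,R)|\le O(R^D)$ for $R\ge1$. In particular, the degrees are bounded by some $\Delta$.

\subsection{A multiscale conformal weight}

A barrier of $O(K)$ balls of radius $s$ fills a fraction $O(K^{1-d})$ of a ball of radius $Ks$. To make crossings long enough, it must receive weight of order $K$. The resulting mean square is $O(K^{3-d})$, which explains the threshold $3$. The \emph{mean}, however, is $O(K^{2-d})$. So for $d>2$ we can lower the area of a given weight by moving slightly in the direction of the barrier, and we can do this at every scale.

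Call $\omega$ \emph{$(a,s)$-good} if it is $s$-admissible and
\begin{equation}\label{eq:good}
\sum_{v\in A}\omega(v)^2\le a|A^s|\qquad\text{for every finite }A\subseteq V(G).
\end{equation}

\begin{lemma}\label{lem:weight}
There is an $\alpha>0$ such that for every large integer $s$, there is an $(O(s^{-\alpha}),s)$-good weight.
\end{lemma}

\begin{proof}
Fix an integer $s_0\ge1$ such that $G$ has no $s_0$-fat $K_h$ minor. The weight $\omega\equiv1$ is $(1,s_0)$-good. We will find constants $K$ and $\theta>0$ such that an $(a,s)$-good weight $\omega$ with $s\ge s_0$ yields a $((1-\theta/4)a,\,30mKs)$-good weight. The lemma then follows by iteration, since goodness is preserved when $s$ increases. The constants $\Lambda,C_1,C_2,C_3$ below do not depend on $K$, $s$ or $a$.

For an integer $K\ge2$, put
\[
u:=2s,\qquad\ell:=Ks,\qquad R:=6m\ell,\qquad n:=8R/s.
\]
Let $Y$ be a maximal set with pairwise distances greater than $\ell$. Then $Y^\ell=V(G)$, and the balls $B(y,\ell/2)$ are disjoint. By \eqref{eq:growth}, each ball of radius $4R$ contains at most $\Lambda$ points of $Y$. Take $\mu$ from Lemma~\ref{lem:barrier}, and define
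\[
g(v):=\mu(B(v,3u))\le C_1K,\qquad\omega':=\Big(\frac Rs\,g+\frac18\Big)\omega.
\]

\emph{The weight $\omega'$ is $R$-admissible.} Cut an $R$-crossing $\gamma$ into consecutive $u$-crossings and a remainder. Each $u$-crossing has $\omega$-length at least $u-s=s$. If there are at least $n$ of them, then $\len_\omega(\gamma)\ge8R$.

Otherwise $\gamma$ is covered by $n$ balls of radius $u$, so $\mu(\gamma^{2u})\ge1$. For $z\in\gamma^{2u}$, choose $v\in\gamma\cap B(z,2u)$. One end of $\gamma$ is at distance at least $R/2\ge u$ from $v$. Following $\gamma$ from $v$ toward that end gives a $u$-crossing inside $B(z,3u)$. Since $g=\sum_z\mu(z)\1_{B(z,3u)}$, we obtain $\len_{g\omega}(\gamma)\ge s\,\mu(\gamma^{2u})\ge s$. In both cases $\len_{\omega'}(\gamma)\ge R$, and \eqref{eq:cross} applies.

\emph{The product $\omega\omega'$ is small.} For $y\in Y$ and $z\in B(y,3R)$, the two sides of \eqref{eq:growth} give
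\[
|B(z,7s)|\le C(7s/R)^d\,|B(y,4R)|\le C_2K^{-d}\,|B(y,\ell/2)|.
\]
Each $\mu_y$ has mass $O(K)$, and it charges $A^{3u}$ only if $B(y,\ell/2)\subseteq A^{5R}$. Applying \eqref{eq:good} to the balls $B(z,3u)$ therefore yields
\[
\sum_{v\in A}g(v)\omega(v)^2\le a\sum_{z\in A^{3u}}\mu(z)\,|B(z,7s)|\le aC_3K^{1-d}\,|A^{5R}|.
\]
Recall that $R/s=6mK$. Since $d>2$, we can fix $K$ so that $6mC_3K^{2-d}\le1/8$. Then
\begin{equation}\label{eq:product}
\sum_{v\in A}\omega(v)\omega'(v)\le\frac a4\,|A^{5R}|.
\end{equation}

Now let $\theta:=(6mC_1K^2+1)^{-1}$, so that $\theta\omega'\le\omega$. The weight $\hat\omega:=(1-\theta)\omega+\theta\omega'$ is $R$-admissible, and $\hat\omega^2\le(1-\theta)\omega^2+3\theta\omega\omega'$. By \eqref{eq:good} and \eqref{eq:product}, it is $((1-\theta/4)a,5R)$-good.
\end{proof}

\subsection{From weights to exit times}

Without stationarity we cannot use Markov type. We use instead the fact that the walk averages $\omega^2$ over distances much smaller than the distance it travels. Let $\sigma_r:=\min\{t:\dist(X_0,X_t)=r\}$.

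\begin{lemma}\label{lem:exit}
There is a $\beta>2$ such that $\sup_x\Pr_x[\sigma_r\le r^\beta/2]\to0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ so that $\beta:=(1-\delta)(2+\alpha/D)>2$. For large $r$, put $s:=\lceil r^{(1-\delta)/D}\rceil$ and $\lambda:=s^{-D}$. Let $\omega$ be $(a,s)$-good with $a\le O(s^{-\alpha})$. Then $\lambda^2a\le O(r^{-\beta})$. Also \eqref{eq:good} gives $\omega^2\le O(s^D)$, so $\lambda\omega\le1$.

Let $Lf(v):=\sum_{w\sim v}(f(w)-f(v))$, a bounded operator on $\ell^2(V(G))$, and let $\mathcal E(f):=\sum_{\{v,w\}\in E(G)}(f(v)-f(w))^2$. Fix $x$ and set $\psi:=\lambda\min(\dist_\omega(x,\cdot),r)$. Using $\cosh z-1\le z^2$ for $|z|\le1$,
\begin{align*}
\langle f,e^\psi Le^{-\psi}f\rangle
&=-\mathcal E(f)+2\sum_{\{v,w\}\in E(G)}\big(\cosh(\psi(v)-\psi(w))-1\big)f(v)f(w)\\
&\le-\mathcal E(f)+\Delta\lambda^2\sum_v\omega(v)^2\max_{B(v,1)}f^2\\
&\le-\mathcal E(f)+\Delta\lambda^2a\sum_v\max_{B(v,2s)}f^2.
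\end{align*}
The last line follows by applying \eqref{eq:good} to the superlevel sets of $v\mapsto\max_{B(v,1)}f^2$ and integrating.

By Cauchy--Schwarz along a geodesic, $\max_{B(v,2s)}f^2$ is at most $2f(v)^2$ plus $4s$ times the energy of $f$ in $B(v,2s)$. So the last sum is at most $2\|f\|^2+O(s^{D+1})\mathcal E(f)$. Since $\lambda^2s^{D+1}\to0$, the energy term is absorbed for large $r$, and
\[
\langle f,e^\psi Le^{-\psi}f\rangle\le O(r^{-\beta})\|f\|^2.
\]
Hence $\|e^\psi e^{tL}e^{-\psi}\|\le O(1)$ for $t\le2r^\beta$. For such $t$, and for $\dist(x,y)=r$, the kernel $q_t$ of $e^{tL}$ satisfies
\[
q_t(x,y)\le O(e^{-\psi(y)})\le O(e^{-\lambda(r-s)})\le O(e^{-cr^\delta}).
\]

The continuous-time walk generated by $L$ has jump chain $\{X_t\}$ and jump rates in $[1,\Delta]$. Given $\sigma_r\le r^\beta/2$, it reaches distance $r$ by time $r^\beta$ with probability at least $1/2$. It then stays put for a unit of time with probability at least $e^{-\Delta}$. Therefore
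\[
\Pr_x[\sigma_r\le r^\beta/2]\le2e^\Delta\int_0^{2r^\beta}\sum_{y:\,\dist(x,y)=r}q_t(x,y)\,dt\le O\big(r^{\beta+D}e^{-cr^\delta}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an integer $r_0$ beyond which the supremum in Lemma~\ref{lem:exit} is at most $1/16$. We may assume $r\le T$. Put $\varrho:=\max(r_0,\lceil(8T/r)^{1/(\beta-1)}\rceil)$ and $j:=\lfloor r/\varrho\rfloor$.

To reach distance $r$, the walk must make $j$ successive displacements of size $\varrho$. If $j\ge1$, then $j\varrho^\beta/4\ge r\varrho^{\beta-1}/8\ge T$. So on the event $\{\sigma_r\le T\}$, at least half of these displacements take at most $\varrho^\beta/2$ steps. By the strong Markov property,
\[
\Pr_x[\sigma_r\le T]\le2^j\,16^{-j/2}\le2^{1-r/\varrho}.
\]
This also holds when $j=0$. Finally, $r/\varrho\ge c(r^\beta/T)^{1/(\beta-1)}$.
\end{proof}

\section{Unimodular graphs with fluctuating volumes}

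\subsection{Weights of vanishing area}

Let $(G,\rho)$ be as in Theorem~\ref{thm:random}. Norms and inner products now refer to $L^2(\tilde\Pr)$. Let $\mathcal A$ be the convex set of nonnegative $\omega\in L^2(\tilde\Pr)$ such that, for some deterministic $s$, the weight $v\mapsto\omega(G,v)$ is almost surely $s$-admissible. We may use auxiliary randomness to construct such a weight, since averaging over it preserves $s$-admissibility.

\begin{lemma}\label{lem:vanish}
It holds that $\inf_{\omega\in\mathcal A}\|\omega\|=0$.
\end{lemma}

\begin{proof}
Let $\omega_*$ be the element of least norm in the closure of $\mathcal A$, so that
\begin{equation}\label{eq:projection}
\|\omega_*\|^2\le\langle\omega_*,\omega\rangle\qquad\forall\omega\in\mathcal A.
\end{equation}
Fix $\e\in(0,1)$. For an even integer $\ell\ge4$, put $R:=6m\ell$. Call $v$ \emph{regular} if $|B(v,\ell/4)|\ge\kappa\ell^d$ and $|B(v,9R)|\le\ell^d/\kappa$, and let $U$ be the set of remaining vertices. By \eqref{eq:tight}, we can fix $\kappa$ so that $\tilde\Pr[\rho\in U]\le\e^2$ for all $\ell$. Below, $C$ denotes constants depending only on $\e,\kappa,h$.

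Let $Y$ be a maximal set of regular vertices with pairwise distances greater than $\ell/2$. To choose it equivariantly, repeatedly assign independent uniform labels, and add each available vertex whose label is the smallest within distance $\ell/2$. The balls $B(y,\ell/4)$ are disjoint. Hence each ball of radius $4R$ contains at most $\kappa^{-2}$ points of $Y$, and by mass transport $\Pr[\rho\in Y]\le1/(\kappa\ell^d)$.

For an integer $0\le u\le\ell$, apply Lemma~\ref{lem:barrier} with $n:=\lceil(R/\e+1)/(u+1)\rceil$. Mass transport gives
\begin{equation}\label{eq:density}
\E[\mu(\rho)]\le C\ell^{1-d}/(u+1).
\end{equation}
Call an $R$-crossing \emph{short} if it lies in $Y^\ell$ and has fewer than $R/\e$ edges. Every short crossing $\gamma$ satisfies $\mu(\gamma^{2u})\ge1$.

If a crossing contains a vertex $v\notin Y^\ell$, then $B(v,\ell/2)\subseteq U$, so the crossing has at least $\ell/2$ edges inside $U$. Thus, whenever a bounded equivariant weight $w$ gives length at least $R$ to all short crossings, the weight $\e+12m\1_U+w$ is $R$-admissible. By \eqref{eq:projection},
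\begin{equation}\label{eq:reduce}
\|\omega_*\|^2\le(1+12m)\e\|\omega_*\|+\langle\omega_*,w\rangle.
\end{equation}

\emph{Case (B).} Take $u=0$ and $w:=2R\min(\mu,1)$. By \eqref{eq:density}, $\E[w(\rho)]\le C\ell^{2-d}$ and $\E[w(\rho)^2]\le C\ell^{3-d}$. The degrees are bounded and $d\ge3$. So as $\ell\to\infty$, the weights $w$ stay bounded in $L^2(\tilde\Pr)$ and tend to $0$ in $L^1(\tilde\Pr)$. Hence $\langle\omega_*,w\rangle\to0$.

\emph{Case (A).} Take $\ell=Ku$ with $K$ even, and let $\eta>0$. Let $H$ be the set of $z$ with $|B(z,5u)|\ge\eta K^{d-2}u^d$. For $j\in\{3,4,5\}$, define
\[
g_j(v):=\1_{H^{ju}}(v)+\mu(B(v,ju)\setminus H)\le CK.
\]
If $z\in\gamma^{2u}$ for a short crossing $\gamma$, then $\gamma$ has at least $u$ edges inside $B(z,3u)$. It follows that $\len_{g_3}(\gamma)\ge u$, whether or not $\gamma^{2u}$ meets $H$. So we may take $w:=6mKg_3$. By mass transport and \eqref{eq:density},
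\[
\E[g_5(\rho)]\le\Pr\big[|B(\rho,10u)|\ge\eta K^{d-2}u^d\big]+\eta K^{d-2}u^d\,\E[\mu(\rho)]\le\tau(10^{-d}\eta K^{d-2})+\frac{C\eta}K.
\]
Fix $\eta$ with $C\eta\le\e$. Then use (A) to fix $K$ so that $\E[g_5(\rho)]\le2\e/K$ for every $u$.

It remains to check that $\omega_*$ does not concentrate on the barriers. Let $P$ be the Markov operator, and let $A_u:=\frac1u\sum_{t=0}^{u-1}P^t$. This operator is self-adjoint, and $g_3\le A_ug_4\le g_5$. Let $\phi:=d\Pr/d\tilde\Pr=\E[\deg(\rho)]/\deg(\rho)$ and $b:=\tilde\E[\omega_*]\le\|\omega_*\|$. Then
\[
\langle\omega_*,g_3\rangle\le\langle\omega_*,A_ug_4\rangle\le b\,\langle\phi,g_5\rangle+\langle A_u(\omega_*-b\phi),g_4\rangle.
\]
The function $\omega_*-b\phi$ has mean zero, and $g_4\le CK$. By the mean ergodic theorem, the last term tends to $0$ as $u\to\infty$. Since $\langle\phi,g_5\rangle=\E[g_5(\rho)]$, we get $\limsup_u\langle\omega_*,w\rangle\le12m\e\|\omega_*\|$.

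In both cases \eqref{eq:reduce} gives $\|\omega_*\|\le(1+24m)\e$, and $\e$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Fix $\delta,\kappa>0$ and an $s$-admissible $\omega\in\mathcal A$. Take $T$ large enough that $r:=\lceil\delta\sqrt T\rceil\ge\max(s,2)$. Let $Z$ contain each vertex independently with probability $r^{-d}$, and put $f:=\min(r,\dist_\omega(\cdot,Z^r))$. Reversibility, the spectral theorem and the inequality $1-x^T\le T(1-x)$ on $[-1,1]$ give the Markov type bound \cite{Ball92}
\[
\tilde\E\big[(f(X_T)-f(X_0))^2\big]\le T\,\tilde\E\big[(f(X_1)-f(X_0))^2\big]\le T\|\omega\|^2.
\]

Let $\mathcal Q$ be the event that $\dist(X_0,X_T)>4r$, $|B(X_0,r)|\ge\kappa r^d$ and $|B(X_T,3r)|\le r^d/\kappa$. On $\mathcal Q$ these two balls are disjoint. With conditional probability at least $c(\kappa)>0$, the set $Z$ meets the first and misses the second, in which case $f(X_0)=0$ and $f(X_T)=r$. Hence
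\[
\tilde\Pr[\mathcal Q]\le\frac{\|\omega\|^2}{c(\kappa)\delta^2}.
\]
By Lemma~\ref{lem:vanish}, $\tilde\Pr[\mathcal Q]\to0$ as $T\to\infty$. By stationarity and \eqref{eq:tight}, the two volume conditions fail with probability tending to $0$ as $\kappa\to0$, uniformly in $T$. Since $d\Pr/d\tilde\Pr$ is bounded, the theorem follows.
\end{proof}

\subsection{A diffusive graph with the critical volume tail}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $q:=1/(d-2)>1$, and let $\{\xi_i:i\in\Z\}$ be independent nonnegative integers with $\Pr[\xi_i\ge j]=2^{-qj}$. Put $\eta(n):=\max_i(\xi_i-|n-i|)$. This function is nonnegative and $1$-Lipschitz, and $\Pr[\eta(0)\ge j]\le O(2^{-qj})$. In particular, $\E[2^{\eta(0)}]<\infty$.

Independently, take the nested dyadic partitions of $\Z$ with a uniform $2$-adic shift. Tile the column $\{n\}\times\Z$ by the dyadic intervals of length $2^{\eta(n)}$, and let $G$ be the adjacency graph of the resulting tiling of $\Z^2$. It is planar with degrees at most $6$. Root it at the tile containing the origin, and bias the law by $2^{-\eta(0)}$. The tiling is stationary and ergodic under $\Z^2$, so $(G,\rho)$ is unimodular and ergodic. The bias has bounded density, so we may ignore it in the volume estimates.

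\emph{Volumes.} For an integer $r\ge1$, let $J:=\max_{|n|\le r}\eta(n)$. Each step in $B(\rho,r)$ advances at most $2^J$ rows. Conversely, one can move to a column where $\eta=J$, take up to $r$ vertical steps, and then move horizontally. Thus
\[
|B(\rho,r)|\le O(r^22^J),\qquad|B(\rho,4r)|\ge r2^J\sum_{|n|\le r}2^{-\eta(n)}.
\]
The last sum grows linearly, by the ergodic theorem. A union bound gives $\Pr[2^J\ge xr^{d-2}]\le O(x^{-q})$, and independence gives $\Pr[2^J<r^{d-2}/x]\le e^{-cx^q}$ for $x\ge1$. This proves \eqref{eq:tight} and the bound on $\tau$.

\emph{Speed.} The column $N_t$ of $X_t$ is a reversible Markov chain on $\Z$. The edge $\{n,n+1\}$ has conductance $c_n:=2^{-\min(\eta(n),\eta(n+1))}$, and there is a holding weight $2^{1-\eta(n)}$ at $n$. Define $\varphi$ by $\varphi(0)=0$ and $\varphi(n+1)-\varphi(n)=1/c_n$.

Since $\E[1/c_0]<\infty$, the ratio $\varphi(n)/n$ converges to a positive constant. For the same reason, under $\tilde\Pr$ the martingale $\varphi(N_t)$ has stationary, ergodic, square-integrable increments. By the martingale central limit theorem, $N_T/\sqrt T$ converges under $\tilde\Pr$ to a nondegenerate Gaussian. The claim follows because $\dist(X_0,X_T)\ge|N_T|$ and $\tilde\Pr\le6\,\Pr$.
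\end{proof}

\section{Conformal growth from separators}

Fix a family with $k$-dimensional separators; implicit constants depend on the family. We use two standard observations (cf.\ \cite{LT80}).
\begin{enumerate}
\item[(S1)] Given an $n$-vertex subgraph and a set $W$ of its vertices, one can delete $O(n^{1-1/k})$ vertices so that no component contains more than half of $W$. Indeed, keep splitting the component that does. The costs form a geometric series.
\item[(S2)] Suppose that each $j$-vertex piece of a graph with $j>t$ can be broken into components of size at most $2j/3$ at cost $Aj^{1-1/k}$. Then the graph can be broken into components of size at most $t$ at cost $O(At^{-1/k})$ per vertex. Indeed, each split charges $Aj^{-1/k}$ to each vertex of the piece, and these charges form a geometric series.
\end{enumerate}
Placing a large weight on the vertices deleted in (S2) gives only $\dcg\le2k$. To reach $k+1$, we apply the separator hypothesis to a sparse random subgraph made of short paths.

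\subsection{Flows along short paths}

Let $R$ be a large integer, and put
\[
L:=\log R,\qquad t:=R^{k-1}L^{11k},\qquad N:=R^2tL.
\]
Let $G$ be a subgraph of a member of the family with at most $R^{2k}$ vertices, and let $U\subseteq V(G)$ be nonempty. A \emph{flow} assigns nonnegative amounts to oriented paths that have at most $R$ edges and distinct endpoints in $U$. Its \emph{value} is the total amount. Call it \emph{feasible} if at most $R^2$ passes through any vertex, at most $1$ starts or ends at any vertex, and at most $1/N$ goes from $x$ to $x'$ for any $x,x'\in U$.

\begin{lemma}\label{lem:flow}
For large $R$, every feasible flow has value at most $|U|/100$.
\end{lemma}

\begin{proof}
Suppose that $f$ is feasible with a larger value. Call a probability \emph{negligible} if it is smaller than every power of $R$. By the Chernoff bound, if independent $[0,b]$-valued variables have total mean at most $b$, then their sum exceeds $Lb$ with negligible probability.

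\emph{Sampling endpoints.} Let $S,S'$ be independent subsets of $U$, each containing every vertex independently with probability $p:=R^{-2}$. Let $f'$ be $f/p$ restricted to paths from $S$ to $S'$, and let $W:=S\cup S'$. Outside an event of negligible probability, the following hold for all $x$ and $v$.
\begin{enumerate}
\item[(i)] The amount of $f/p$ from $x$ to $S'$ is at most $L$. Here the terms are at most $1/(pN)\le1$, and the mean is at most $1$.
\item[(ii)] The amount of $f$ that passes through $v$ and ends in $S'$ is at most $L$. Here the terms are at most $1$, and the mean is at most $pR^2=1$.
\item[(iii)] The amount of $f'$ through $v$ is at most $L^2$. Given $S'$, this is a sum of independent terms indexed by the starting point. They are at most $L$ by (i), and the mean is at most $L$ by (ii).
\end{enumerate}
The value $F'$ of $f'$ satisfies $\E[F'-|W|/400]\ge p|U|/200$ and $F'\le|U|/p$. So we can fix an outcome in which (iii) holds and $F'>|W|/400$.

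\emph{Sampling paths.} Independently for each path $\gamma$, take a Poisson number of copies with mean $L^2f'(\gamma)$. View the copies as the edges of a multigraph $\mathcal D$ on $W$. With probability $1-o(1)$:
\begin{enumerate}
\item[(a)] $\mathcal D$ has at least $L^2|W|/800$ edges;
\item[(b)] every vertex of $G$ lies on at most $L^5$ of the paths;
\item[(c)] every set of $j\le t$ vertices spans at most $L^2j/1600$ edges of $\mathcal D$.
\end{enumerate}
The first two are Poisson tail bounds. For (c), the number of edges spanned is Poisson with mean at most $L^2j^2/(pN)\le Lj$. It exceeds the threshold with probability at most $e^{-L^2j/1600}$, and there are at most $e^{2kLj}$ sets of size $j$.

Consider a piece of $\mathcal D$ with $j>t$ vertices. By (b), its vertices and paths form a subgraph of $G$ of size $O(L^5Rj)$. Apply (S1) to this subgraph, and delete all paths that meet the separator. This halves the piece at the cost of $O(L^{10}(Rj)^{1-1/k})$ edges.

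By (S2), deleting $O(L^{10}R^{1-1/k}t^{-1/k}|W|)=O(|W|/L)$ edges breaks $\mathcal D$ into components of size at most $t$. By (c), at most $L^2|W|/1600$ edges remain. This contradicts (a).
\end{proof}

\subsection{Constructing the weight}

\begin{lemma}\label{lem:finite}
For every member $G$ of the family and every large integer $R$, there is a weight $\omega\ge1$ with $\sum_v\omega(v)^2\le O(|V(G)|)$ and
\[
|B_\omega(x,R/3)|\le R^{k+1}(\log R)^{O(1)}\qquad\forall x\in V(G).
\]
\end{lemma}

\begin{proof}
By (S2), deleting $O(|V(G)|/R^2)$ vertices leaves components of size at most $R^{2k}$. Give the deleted vertices weight $R$. A ball of radius $R/3$ then uses no edge incident to them. So we may treat each component separately, and assume $|V(G)|\le R^{2k}$.

Let $U\subseteq V(G)$ be nonempty. By Lemma~\ref{lem:flow} and linear programming duality, there are nonnegative functions $y$ on $V(G)$, $z$ on $U$ and $w$ on $U\times U$ with
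\[
R^2\sum y+\sum z+\frac1N\sum w\le\frac{|U|}{100},\qquad\sum_{v\in\gamma}y(v)+z(x)+z(x')+w(x,x')\ge1.
\]
The second inequality holds for every path $\gamma$ with at most $R$ edges between distinct $x,x'\in U$. We may assume $y\le1$. Put $\omega_U:=8Ry$, so that $\sum\omega_U^2\le|U|$.

Call $x\in U$ \emph{settled} if $z(x)\le1/4$ and $\sum_{x'}w(x,x')\le N/4$. At least half of $U$ is settled. For settled $x$, at most $N$ vertices $x'$ have $w(x,x')\ge1/4$. For any other settled $x'\ne x$, every path from $x$ to $x'$ either has more than $R$ edges or has $\sum_{v\in\gamma}y(v)\ge1/4$. So at most $N+1$ settled vertices are at $(1+\omega_U)$-distance less than $R$ from $x$.

Start from $U_0=V(G)$, and let $U_{i+1}$ be the unsettled part of $U_i$. This ends after $O(L)$ rounds. The weight $\omega:=1+\max_i\omega_{U_i}$ satisfies $\sum\omega^2\le6|V(G)|$. Each of its balls of radius $R/3$ contains at most $N+1$ vertices settled in any one round.
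\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
On each finite graph of the sequence, let $\omega_i$ be the weight of Lemma~\ref{lem:finite} for $R=2^i$, where $i\ge i_0$. Put $\omega:=(\sum_{i\ge i_0}i^{-2}\omega_i^2)^{1/2}$. Its mean square is $O(1)$, and its balls of radius $2^i/(3i)$ have at most $2^{(k+1)i}i^{O(1)}$ vertices.

The weighted graphs are tight, so a subsequence converges to a unimodular weight on $(G,\rho)$. This weight is bounded away from zero, and its second moment is finite by Fatou's lemma. The volume bounds pass to open balls in the limit, since a violation is witnessed by finitely many strict inequalities. Normalizing the weight gives $\dcg(G,\rho)\le k+1$.
\end{proof}

\subsection{Transient limits with small separators}

\begin{proof}[Proof of Theorem~\ref{thm:transient}]
Take a large integer $a$, and put $M:=2^{a+1}$ and $b:=a+\lfloor(k-1)(a+1)\rfloor$. Then $2^{b-a}\le M^{k-1}$, and $\kappa:=b/(a+1)\ge k-\e$.

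Fix $j\ge1$. For $1\le n<M^{j+1}$, let $\nu(n)$ be the largest $i$ with $M^i\mid n$. Define
\[
\eta(n):=\max_{n'}\big(\nu(n')-|n-n'|\big),\qquad S(n):=\{i\ge1:\ i\le a\eta(n)\ \text{ or }\ \lceil i/b\rceil=\nu(n)\}.
\]
The graph $G_j$ has one column for each $n$. The vertices of column $n$ are the cosets in $\Z_2^{bj}$ of the coordinate subgroup $\Z_2^{S(n)}$. Cosets in consecutive columns are adjacent if they intersect. Every coordinate belongs to some $S(n)$, so $G_j$ is connected. Its degrees are bounded, since $|S(n)\triangle S(n+1)|\le a+2b$.

\emph{Separators.} Let $H$ be a connected subgraph whose columns form an interval $I$ with $|I|\le M^i$. All its vertices lie in one coset of $\Z_2^{S(I)}$, where $S(I):=\bigcup_{n\in I}S(n)$. Let $n_*\in I$ maximize $\eta$, and put $J:=\eta(n_*)$. All but at most one $n\in I$ satisfy $\nu(n)\le\min(J,i)$. Therefore
\[
|S(I)\setminus S(n_*)|\le(b\min(J,i)-aJ)_++b\le(b-a)i+b.
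\]
So $H$ has at most $w:=2^bM^{(k-1)i}$ vertices in column $n_*$.

Delete these vertices, and repeat in each component. The deleted neighbors of any component arising in this process lie in the two columns that border it, with at most $w$ in each. This gives a tree decomposition of $H$ with bags of size at most $3w$, and hence a balanced separator of size at most $3w$.

Given any subgraph with $N$ vertices, delete its least populated residue class of columns modulo $M^i$. Then apply the above to the largest remaining component. The total cost is at most $NM^{-i}+3w$, which is $O(N^{1-1/k})$ when $M^i\asymp N^{1/k}$.

\emph{Return probabilities.} The distributional limit $(G,\rho)$ has the same description, with columns indexed by $\Z$ and cosets taken in $\bigoplus_{i\ge1}\Z_2$. Now $\nu(n)$ is the valuation of $n+\zeta$ for a uniform $M$-adic integer $\zeta$. The law is biased by $2^{-|S(0)|}$, and $\rho$ is the zero coset in column $0$.

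The column $N_t$ of $X_t$ is the walk on $\Z$ with conductances $c_n:=2^{-|S(n)\cap S(n+1)|}\le1$. Since $2^a<M$, we have $\E[1/c_0]\le2^b\,\E[2^{a\eta(0)}]<\infty$. So almost surely the total resistance of $[-r,r]$ is $O(r)$. Fix such an environment. We use two consequences; see \cite[Ch.~2 and 13]{LP16} for the standard facts involved.

First, the expected exit time of $[-r,r]$ is $O(r^2)$ from every starting point. So for $\delta>0$, the walk leaves $[-T^{1/2-\delta},T^{1/2-\delta}]$ by time $2T$, except with probability $O(e^{-cT^{2\delta}})$.

Second, let $r:=\sqrt T\log T$. The expected number of visits to $0$ before leaving $[-r,r]$ is $O(r)$. By the Varopoulos--Carne bound, the walk leaves $[-r,r]$ by time $2T$ with probability smaller than every power of $T$. Even return probabilities are non-increasing, so $\Pr[N_{2T}=0]\le O(T^{-1/2}\log T)$.

Given the column process, a step of $X$ chooses a uniform element of the current coset and moves to the coset containing it in the next column. So if $I$ is the set of columns visited by time $2T$, then
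\[
p_{2T}(\rho,\rho)=\E\big[\1_{\{N_{2T}=0\}}\,2^{|S(0)|-|S(I)|}\big].
\]
The interval $I$ contains every valuation $i$ with $M^{i+1}\le|I|$, so $2^{-|S(I)|}\le O(|I|^{-\kappa})$. Combining these estimates gives
\[
p_{2T}(\rho,\rho)\le O\big(T^{-1/2-\kappa(1/2-\delta)}\log T\big).
\]
Letting $\delta\to0$, we conclude that $\dspunder(G)\ge1+\kappa\ge k+1-\e$. If $\e<k-1$, the return probabilities are summable, and $G$ is transient.
\end{proof}

\begin{thebibliography}{MTTV97}
\small
\bibitem[AL07]{AL07} D. Aldous and R. Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.} 12, 2007.
\bibitem[Bal92]{Ball92} K. Ball. Markov chains, Riesz transforms and Lipschitz maps. \emph{Geom. Funct. Anal.} 2, 1992.
\bibitem[Bar04]{Bar04} M. T. Barlow. Which values of the volume growth and escape time exponent are possible for a graph? \emph{Rev. Mat. Iberoam.} 20, 2004.
\bibitem[BB89]{BB89} M. T. Barlow and R. F. Bass. The construction of Brownian motion on the Sierpi\'nski carpet. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 25, 1989.
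\bibitem[BC13]{BC13} I. Benjamini and N. Curien. Simple random walk on the uniform infinite planar quadrangulation: subdiffusivity via pioneer points. \emph{Geom. Funct. Anal.} 23, 2013.
\bibitem[BLR10]{BLR10} P. Biswal, J. R. Lee and S. Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. \emph{J. ACM} 57, 2010.
\bibitem[BP11]{BP11} I. Benjamini and P. Papasoglu. Growth and isoperimetric profile of planar graphs. \emph{Proc. Amer. Math. Soc.} 139, 2011.
\bibitem[BS01]{BS01} I. Benjamini and O. Schramm. Recurrence of distributional limits of finite planar graphs. \emph{Electron. J. Probab.} 6, 2001.
\bibitem[Dav87]{Dav87} E. B. Davies. Explicit constants for Gaussian upper bounds on heat kernels. \emph{Amer. J. Math.} 109, 1987.
\bibitem[EL21]{EL21} F. Ebrahimnejad and J. R. Lee. On planar graphs of uniform polynomial growth. \emph{Probab. Theory Related Fields} 180, 2021.
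\bibitem[GH20]{GH20} E. Gwynne and T. Hutchcroft. Anomalous diffusion of random walk on random planar maps. \emph{Probab. Theory Related Fields} 178, 2020.
\bibitem[GL22]{GL22} S. Ganguly and J. R. Lee. Chemical subdiffusivity of critical 2D percolation. \emph{Comm. Math. Phys.} 389, 2022.
\bibitem[GM09]{GM09} M. Grohe and D. Marx. On tree width, bramble size, and expansion. \emph{J. Combin. Theory Ser. B} 99, 2009.
\bibitem[GM21]{GM21} E. Gwynne and J. Miller. Random walk on random planar maps: spectral dimension, resistance and displacement. \emph{Ann. Probab.} 49, 2021.
\bibitem[GP25]{GP25} A. Georgakopoulos and P. Papasoglu. Graph minors and metric spaces. \emph{Combinatorica} 45, 2025.
\bibitem[Hol26]{Hol26} N. Holden. The Tutte embedding of tree-weighted planar maps converges to Liouville quantum gravity. arXiv:2610.10501, 2026.
\bibitem[KL04]{KL04} S. Keith and T. Laakso. Conformal Assouad dimension and modulus. \emph{Geom. Funct. Anal.} 14, 2004.
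\bibitem[KLPT11]{KLPT11} J. Kelner, J. R. Lee, G. Price and S.-H. Teng. Metric uniformization and spectral bounds for graphs. \emph{Geom. Funct. Anal.} 21, 2011.
\bibitem[Laa00]{Laa00} T. Laakso. Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e inequality. \emph{Geom. Funct. Anal.} 10, 2000.
\bibitem[Lee18]{Lee18} J. R. Lee. Discrete uniformizing metrics on distributional limits of sphere packings. \emph{Geom. Funct. Anal.} 28, 2018.
\bibitem[Lee21]{Lee21} J. R. Lee. Conformal growth rates and spectral geometry on distributional limits of graphs. \emph{Ann. Probab.} 49, 2021. arXiv:1701.01598.
\bibitem[LP16]{LP16} R. Lyons and Y. Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.
\bibitem[LT80]{LT80} R. J. Lipton and R. E. Tarjan. Applications of a planar separator theorem. \emph{SIAM J. Comput.} 9, 1980.
\bibitem[MTTV97]{MTTV97} G. L. Miller, S.-H. Teng, W. Thurston and S. A. Vavasis. Separators for sphere-packings and nearest neighbor graphs. \emph{J. ACM} 44, 1997.
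\end{thebibliography}

\end{document}
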